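\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{problem}[equation]{Problem}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hess}{Hess}
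\DeclareMathOperator{\res}{res}

\begin{document}

\title{Hidden symmetry and obstructions to non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed manifolds that carry metrics with both non-negative Ricci curvature and almost non-negative sectional curvature, and are finitely covered by a product of spheres and a torus, but are not homotopy equivalent to any manifold of non-negative sectional curvature. The obstruction comes from a general theorem: suitable bundles over flat manifolds force every non-negatively curved metric to have a prescribed finite group of isometries on its universal cover, with fixed point sets of prescribed cohomology. This also gives a version of the Fang--Grove splitting theorem for reflection groups with no symmetry assumption. In addition, we answer a question of Fang and Grove on parallel summands of normal bundles of souls.
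\end{abstract}

\maketitle

Few general obstructions are known to the existence of non-negative sectional curvature on a closed manifold (cf.\ the surveys \cite{Wi2,Zi}). They come mainly from two sources. One is the splitting theorem of Cheeger and Gromoll \cite{CG1,CG2}, which requires only non-negative \emph{Ricci} curvature. The other is comparison geometry, which yields Gromov's bounds for the number of generators of $\pi_1$ and for the Betti numbers \cite{Gr1,Gr2}, and the nilpotency theorems of \cite{FY,KPT}. These require only \emph{almost non-negative} curvature, i.e., metrics with $\sec\ge-\epsilon$ and $\diam\le 1$ for every $\epsilon>0$.

Neither of the two weaker conditions implies the existence of a metric with $\sec\ge0$. This is shown by the examples of Sha and Yang \cite{SY} and by nilmanifolds, respectively. To our knowledge it has been open whether the two conditions together do. Our main result is the following \emph{Separation Theorem}.

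\begin{main}\label{A}
In every sufficiently large dimension there is a closed manifold $M$ with the following properties.
\begin{enumerate}
\item For each $\epsilon>0$ it has a metric with $\Ric\ge0$, $\sec\ge-\epsilon$ and $\diam\le1$.
\item A finite cover of $M$ is diffeomorphic to $\Sph^3\times\Sph^3\times\Sph^7\times\T^k$.
\item It is not homotopy equivalent to any complete manifold with $\sec\ge0$.
\end{enumerate}
\end{main}

For metrics \emph{invariant} under a given group, much stronger restrictions are available. Examples are the obstructions in cohomogeneity one of \cite{GVWZ}, and our starting point, the work of Fang and Grove \cite{FG}, which shows how rigid non-negative curvature becomes in the presence of a reflection group. Since curvature bounds do not survive averaging, such results ordinarily say nothing about the underlying manifold. We show that finite symmetry can be imposed by the homotopy type alone.

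Recall that the universal cover of a closed manifold $M'$ with $\sec\ge0$ is a Riemannian product $N'\times\R^l$ with $N'$ compact. We call $N'$ the \emph{compact factor} of $M'$, and write $N\times_\G X$ for the quotient of $N\times X$ by a diagonal action. The source of Theorem \ref{A} is the following \emph{Symmetry Theorem}.

\begin{main}\label{B}
For every finite group $\G$ and every $n$ there is, in each sufficiently large dimension, a closed flat manifold $X$ with a free isometric $\G$ action and the following property.

Let $N$ be any closed simply connected smooth $\G$-manifold of dimension $n$, and let $M'$ be any closed manifold with $\sec\ge0$ that is homotopy equivalent to $N\times_\G X$. Then $\G$ acts isometrically on the compact factor $N'\simeq N$ of $M'$, in such a way that
\[
H^*(N'^{\,\V};\F_p)\cong H^*(N^{\V};\F_p)
\]
as graded algebras, for every prime $p$ and every elementary abelian $p$-subgroup $\V\subset\G$.
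\end{main}

Fixed point sets of isometries are totally geodesic. Thus $N\times_\G X$ has no metric with $\sec\ge0$ unless each $N^\V$ has the mod $p$ cohomology of a non-negatively curved manifold. Ricci curvature bounds do not pass to fixed point sets, and almost non-negative curvature allows them to be nilmanifolds. The following example exploits both facts.

\smallskip
{\sc Model Example}. Let $\G=\Z_5$ act on $\C$ by the fifth roots of unity. It then acts on the round spheres
\[
\Sph^3=(\R\oplus\C)\cup\{\infty\},\qquad \Sph^6=(\R^2\oplus\C^2)\cup\{\infty\}.
\]
Let $q:\Sph^3\times\Sph^3\to\Sph^6$ be a smooth equivariant map, equivariantly homotopic to the collapse onto the smash product, and put
\[
\xi=q^*T\Sph^6\oplus\C,\qquad N=\Sph(\xi).
\]
This is an open book in the sense of \cite{FG}. Because $T\Sph^6\oplus\R$ is trivial, $N$ is diffeomorphic to $\Sph^3\times\Sph^3\times\Sph^7$. Its fixed point set, however, is a Heisenberg nilmanifold. The manifold in Theorem \ref{A} is $N\times_\G X$.

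\smallskip
Theorem \ref{B} sends reflections to reflections. Combined with \cite{FG}, it gives a \emph{Splitting Theorem} in which no symmetry is assumed.

\begin{maincor}\label{C}
For any $a_1,\dots,a_\ell\ge2$ there is a closed locally symmetric space $M$, finitely covered by $\Sph^{a_1}\times\dots\times\Sph^{a_\ell}\times\T^k$, with the following property. The compact factor of every closed manifold with $\sec\ge0$ homotopy equivalent to $M$ is a Riemannian product $N_1\times\dots\times N_\ell$, where $N_j$ is diffeomorphic to the standard sphere $\Sph^{a_j}$.
\end{maincor}

For the finite cover itself both conclusions can fail. Indeed, $\Sph^2\times\Sph^2$ has irreducible metrics with $\sec\ge0$, and even with $\sec>0$ by \cite{BH}, and there are exotic spheres with $\sec\ge 0$ \cite{GM}.

The open books of \cite{FG} led their authors to ask whether sums and quotients of non-negatively curved bundles with a common soul are obstructed from having non-negative curvature \cite[Problem 3.10]{FG}. In particular, they left open whether a trivial summand spanned by parallel fields can be cancelled \cite[Remark 3.6]{FG}. For quotients the answer is given by the following \emph{Cancellation Theorem}, where $\varepsilon$ denotes the trivial line bundle.

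\begin{main}\label{D}
{\rm(1)} Let $S$ be a soul of an open manifold with $\sec\ge0$. Every parallel subbundle of its normal bundle, and hence every quotient by one, has a complete metric with $\sec\ge0$ and soul isometric to $S$.

{\rm(2)} There is a vector bundle $\nu$ over a closed locally symmetric space, trivial in a finite cover, such that $\nu\oplus\varepsilon$ has a complete metric with $\sec\ge0$ but the total space of $\nu$ has none.
\end{main}

The closest earlier obstructions are those of \"Ozaydin and Walschap \cite{OW} for flat souls, and of Belegradek and Kapovitch \cite{BK1,BK2} for souls with infinite fundamental group. These already show that cancellation can fail, e.g., for plane bundles over $\T^2$. The obstructions in \cite{BK1,BK2} are detected in a finite cover $C\times\T^k$, and so vanish for our examples.

Several of our topological ideas have classical origins. Actions on products of spheres whose fixed point sets are twisted sphere bundles are due to Bredon \cite[Ch.~VII]{Br}. The manifold $X$ is built by a tower of group embeddings that kill homology, in the spirit of Kan and Thurston \cite{KT} and of \cite{BDH}. Fixed point sets are recovered by the theorem of Dwyer and Wilkerson \cite{DW}.

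Our examples have very large dimension, and their infinite fundamental group is essential. We do not settle whether Theorem \ref{A} has an analogue with finite fundamental group, nor the question of \cite{FG} about sums.

\smallskip
The paper is organized as follows. Section 1 constructs the tower of flat manifolds. In Section 2 we show that any isometric action of its top group on a closed non-negatively curved $n$-manifold factors through $\G$ on the lower levels. Section 3 determines the fixed point sets of the resulting $\G$ action and proves Theorem \ref{B}. Theorem \ref{A} and Corollary \ref{C} are derived in Section 4, and Theorem \ref{D} in Section 5.

\section{Preliminaries and the flat tower}

We use the structure theorem of Cheeger and Gromoll \cite{CG1,CG2} in the following form.

\begin{thm}[Cheeger--Gromoll]\label{CG}
The universal cover of a closed manifold with $\sec\ge0$ is isometric to $N'\times\R^l$ with $N'$ compact, and its isometry group is $\Isom(N')\times\Isom(\R^l)$.
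\end{thm}

For a finite group $\G$, we adopt the following terminology.
\begin{itemize}
\item A \emph{$\G$-block} is a closed connected flat manifold $X$ with $H_1(X;\Z)$ finite, together with a free isometric $\G$ action.
\end{itemize}
Blocks are obtained by a variant of the standard constructions of flat manifolds with given holonomy (cf.\ \cite{AK,HS}).

\begin{lem}[Blocks]\label{blocks}
Every finite group $\G$ has a $\G$-block.
\end{lem}

\begin{proof}
First let $\G=\Z_p$ with $p$ prime, and let $\zeta$ be a primitive $p$-th root of unity. Give the torus $T=(\Z[\zeta]\otimes\R)/\Z[\zeta]$ a flat metric invariant under multiplication by $\zeta$. The class $u\in T$ of $1/(1-\zeta)$ has order $p$ and satisfies $\zeta u=u$. So each pair of linear forms $\alpha,\alpha'$ on $\F_p^3$ defines an isometric action of $\F_p^3$ on $T$ by
\[
v\cdot z=\zeta^{\alpha(v)}z+\alpha'(v)u .
\]
Fix a plane $A\subset\F_p^3$, and let $T'$ be the product of these tori over all pairs with $\alpha|_A\neq0$.

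For each $v\ne0$ there is such a pair with $\alpha(v)=0$ and $\alpha'(v)\neq0$. Hence $\F_p^3$ acts freely on $T'$. Since $\zeta$ fixes no non-zero vector of $H_1(T;\R)$, the group $A$ fixes none of $H_1(T';\R)$. Thus $X_p=T'/A$ is a block for $\F_p^3/A\cong\Z_p$.

In general, for a subgroup $\mathsf C\cong\Z_p$ of $\G$ consider the maps $f:\G\to X_p$ with $f(cg)=cf(g)$ for $c\in\mathsf C$. They form a product of copies of $X_p$, on which $\G$ acts isometrically by $(hf)(g)=f(gh)$. Evaluation at $1$ is $\mathsf C$-equivariant, so $\mathsf C$ acts freely. The product of these manifolds over all subgroups of prime order is a $\G$-block.
\end{proof}

Given a $\G$-block $X$ and $m\ge2$, choose a $\Z_m$-block $Y$ and set
\[
X^+=(X^m\times Y)/\Z_m ,
\]
where $\Z_m$ permutes the factors of $X^m$ cyclically. Let $\G$ act diagonally on $X^m$ and trivially on $Y$. Then $\G\times\Z_m$ acts freely on $X^m\times Y$, whose first Betti number vanishes. So $X^+$ is again a $\G$-block.

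The manifold $X^+$ is a bundle over $Y/\Z_m$ with fiber $X^m$, and its monodromy is generated by the cyclic shift. In particular $\pi_1(X)^m$ is a subgroup of $\pi_1(X^+)$, and its $m$ factors are conjugate there. Let
\[
\delta:X\xrightarrow{\ \Delta\ }X^m\subset X^+
\]
be the diagonal followed by the inclusion of a fiber. It is $\G$-equivariant and injective on fundamental groups.

\begin{lem}[Diagonal]\label{diagonal}
{\rm(1)} If the order of $H_1(X;\Z)$ divides $m$, then $\delta$ maps $\pi_1(X)$ into the commutator subgroup of $\pi_1(X^+)$.

{\rm(2)} If $p$ is prime and $p^D$ divides $m$, then $\delta^*$ vanishes on $H^j(X^+;\F_p)$ for $1\le j\le D$.
\end{lem}

\begin{proof}
The $m$ inclusions of $\pi_1(X)$ as a factor induce the same map to $H_1(X^+;\Z)$, and $\delta$ induces their sum. This proves (1).

For (2), a class on $X^+$ restricts to a class in $H^*(X;\F_p)^{\otimes m}$ invariant under the shift $s$. A homogeneous basis of $H^*(X;\F_p)$ gives a basis of the tensor power that $s$ permutes up to sign. An invariant class is therefore a linear combination of sums $b+sb+\dots+s^{c-1}b$, where $b$ is a basis tensor and $c$ is the length of its orbit up to sign. Since $\Delta^*s=\Delta^*$, such a sum restricts to $c\,\Delta^*b$. This is zero if $p$ divides $c$. Otherwise $b$ consists of $m/c\ge p^D$ repetitions of one word, so its degree is either $0$ or greater than $D$.
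\end{proof}

Now fix $\G$ and positive integers $n$ and $D$. Starting from any $\G$-block $X_0$, define $X_{i+1}=X_i^+$ using
\begin{equation}\label{m}
m=m_i=3^{n+1}\,|\G|^D\,|H_1(X_i;\Z)| .
\end{equation}
We call $X_0\to X_1\to\dots\to X_{2D+2}$ the \emph{flat tower} for $(\G,n,D)$. Put $\K_i=\pi_1(X_i)$ and $\Gamma_i=\pi_1(X_i/\G)$. These groups are torsion free and virtually abelian, and there are exact sequences
\[
1\to\K_i\to\Gamma_i\to\G\to1 .
\]
The maps $\delta$ give inclusions $\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_{2D+2}$ compatible with the projections to $\G$.

\section{Metric rigidity: Isometric actions of the tower}

Throughout this section $N'$ is a closed connected $n$-manifold with $\sec\ge0$. We begin by recalling Gromov's short basis argument \cite{Gr1}.

\begin{lem}[Gromov]\label{short}
Every finite subgroup of $\Isom(N')$ is generated by at most $3^n$ elements.
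\end{lem}

\begin{proof}
Choose $x$ with trivial isotropy. Inductively let $g_j$ minimize $d(x,gx)$ among the elements $g$ outside $\langle g_1,\dots,g_{j-1}\rangle$. For $i<j$ we have
\[
d(g_ix,g_jx)\ge d(x,g_jx)\ge d(x,g_ix).
\]
By Toponogov's theorem, minimal geodesics from $x$ to the points $g_jx$ make pairwise angles at least $\pi/3$. The open balls of radius $1/2$ about their initial unit vectors are then disjoint, and lie in the ball of radius $3/2$ in $T_xN'$.
\end{proof}

\begin{lem}[Commuting conjugates]\label{commuting}
Let $\HH_1,\dots,\HH_m\subset\Isom(N')$ be virtually abelian subgroups that are mutually conjugate and commute with one another. If $m>3^n$, then they are abelian.
\end{lem}

\begin{proof}
The hypotheses pass to closures, so assume the $\HH_i$ are closed. Then $\HH=\HH_1\cdots\HH_m$ is a virtually abelian compact Lie group. In particular, the identity components of $\HH$ and of the $\HH_i$ are tori.

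Suppose $\HH_1$ is not abelian. Then it is not generated by its center $Z(\HH_1)$ and its identity component. So $\mathsf Q=\pi_0(\HH_1/Z(\HH_1))$ is non-trivial. Conjugation defines an epimorphism $\HH\to\prod_i\HH_i/Z(\HH_i)$, and hence an epimorphism $\pi_0(\HH)\to\mathsf Q^m$.

Some finite subgroup of $\HH$ meets every component. Indeed, let $T$ be the identity component and $c=|\pi_0(\HH)|$. The extension class in $H^2(\pi_0(\HH);T)$ is killed by $c$, and so comes from the finite group of $c$-torsion points of $T$.

Thus a finite subgroup of $\HH$ maps onto $\mathsf Q^m$. If $p$ is a prime dividing $|\mathsf Q|$, the preimage in it of $\Z_p^m\subset\mathsf Q^m$ needs at least $m$ generators. This contradicts Lemma \ref{short}.
\end{proof}

\begin{prop}[Hidden action]\label{hidden}
In the flat tower for $(\G,n,D)$, every homomorphism $\rho:\Gamma_{2D+2}\to\Isom(N')$ is trivial on $\K_{2D}$. Its restriction to $\Gamma_{2D}$ therefore factors through an isometric action of $\G$.
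\end{prop}

\begin{proof}
Put $m=m_{2D+1}$. Lemma \ref{commuting} applies to the images of the $m$ factors of $(\K_{2D+1})^m\subset\K_{2D+2}$. So the image of this product is abelian, as is the image of its diagonal $\K_{2D+1}$. By Lemma \ref{diagonal}(1), $\K_{2D}$ lies in the commutator subgroup of $\K_{2D+1}$.
\end{proof}

\section{Cohomological rigidity: Fixed point sets}

In this section $\V\subset\G$ is a non-trivial elementary abelian $p$-group, and cohomology has coefficients in $\F_p$. For a $\V$-manifold $Z$, let $Z_\V=(Z\times E\V)/\V$ be the Borel construction. Its cohomology $H^*_\V(Z)$ is an algebra over $R=H^*(B\V)$.

Let $\Lambda_i\subset\Gamma_i$ be the preimage of $\V$. Given a contractible manifold $E$ on which $\Gamma_{2D}$ acts freely and properly, set
\begin{equation}\label{Zi}
Z_i=(Z\times E\times E\V)/\Lambda_i,\qquad 0\le i\le 2D,
\end{equation}
where $\Lambda_i$ acts on $Z$ and $E\V$ through $\V$. Each $Z_i$ is a bundle over $Z_\V$ with fiber $E/\K_i\simeq X_i$. The coverings $Z_i\to Z_{i+1}$ are maps of bundles over $Z_\V$, given on fibers by $\delta$ up to homotopy.

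\begin{lem}[Approximation]\label{approx}
Let $Z$ be connected. In degrees at most $D$, the map $H^*_\V(Z)\to H^*(Z_D)$ is injective, and its image equals that of $H^*(Z_{2D})\to H^*(Z_D)$.
\end{lem}

\begin{proof}
Consider the Serre spectral sequences, with local coefficients, of the bundles $Z_i\to Z_\V$. By \eqref{m} and Lemma \ref{diagonal}(2), the map $Z_i\to Z_{i+1}$ induces zero on $E_2^{a,b}$ for $1\le b\le D$. It therefore does so on all later pages. On $E_2^{a,0}=H^a_\V(Z)$ it induces the identity. Fix $d\le D$.

In the Serre filtration, $H^d(Z_{i+1})\to H^d(Z_i)$ thus maps $F^a$ into $F^{a+1}$ whenever $a<d$. After $D$ steps we land in $F^d$, which is the image of $H^d_\V(Z)$. This gives one inclusion between the two images. The other holds because $Z_D\to Z_\V$ factors through $Z_{2D}$.

For injectivity, suppose $z\in H^d_\V(Z)$ is zero in $E_{r+1}^{d,0}$ for $Z_{i+1}$, where $2\le r\le d$. On the page $E_r$ we then have $z=d_ry$ with $y\in E_r^{d-r,r-1}$. Since $y$ maps to zero, $z$ is already zero in $E_r^{d,0}$ for $Z_i$. A class in the kernel of $H^d_\V(Z)\to H^d(Z_D)$ is zero in $E_\infty^{d,0}$ for $Z_D$. After fewer than $D$ such steps it is zero in $E_2^{d,0}$.
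\end{proof}

To pass to fixed point sets, let $e\in R$ be the product of the Bocksteins of all non-zero classes in $H^1(B\V)$. The Cartan formula extends the action of the Steenrod algebra to $H^*_\V(Z)[e^{-1}]$. Denote by $\mathrm{Un}$ the largest unstable submodule. We need the following result of \cite{DW}.

\begin{thm}[Dwyer--Wilkerson]\label{DW}
For a finite $\V$-CW complex $Z$, restriction induces an isomorphism $\mathrm{Un}\,(H^*_\V(Z)[e^{-1}])\cong R\otimes H^*(Z^\V)$. In particular,
\[
H^*(Z^\V)\cong\F_p\otimes_R\mathrm{Un}\,(H^*_\V(Z)[e^{-1}]).
\]
\end{thm}

Only finitely many degrees are available to us. By a \emph{$D$-equivalence} we mean a graded isomorphism $\varphi:H_\V^{\le D}(Z)\to H_\V^{\le D}(Z')$ that respects the unit, products, multiplication by $R$ and Steenrod operations, whenever the result has degree at most $D$.

\begin{lem}[Finite determinacy]\label{finite}
There is a number $D(n,\V)$ with the following property. If two closed smooth $\V$-manifolds $Z$, $Z'$ of dimension $n$ admit a $D$-equivalence with $D\ge D(n,\V)$, then $H^*(Z^\V)\cong H^*(Z'^{\,\V})$ as graded algebras.
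\end{lem}

\begin{proof}
Put $w=e^{n+1}$, $d=n+\deg w$ and $D(n,\V)=pd+2\deg w$. Triangulate $Z$ equivariantly. The class $e$ restricts to zero on every proper subgroup of $\V$. Induction over the skeleta then shows that $w$ annihilates $H^*_\V(Z,Z^\V)$. Hence $w$ annihilates the kernel and cokernel of
\[
\res:H^*_\V(Z)\to R\otimes H^*(Z^\V).
\]
Let $\{f_j\}$ be a homogeneous basis of $H^*(Z^\V)$, and choose homogeneous $z_j$ with $\res z_j=w\otimes f_j$. These classes have degree at most $d$, and form a basis of $H^*_\V(Z)[e^{-1}]$ over $R[e^{-1}]$. Given a $D$-equivalence $\varphi$, define an $R[e^{-1}]$-linear map
\[
\Phi:H^*_\V(Z)[e^{-1}]\to H^*_\V(Z')[e^{-1}],\qquad \Phi(z_j)=\varphi(z_j).
\]

We claim that $\Phi(z)=\varphi(z)$ in the localization, for all $z\in H_\V^{\le pd}(Z)$. Write $\res z=\sum a_j\otimes f_j$. Then $wz-\sum a_jz_j$ lies in the kernel of $\res$, so
\[
w^2z=\sum wa_jz_j .
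\]
This identity has degree at most $D$. Applying $\varphi$ and dividing by $w^2$ proves the claim.

The classes $1$ and $z_iz_j$ have degree at most $pd$. So do the Bocksteins and the reduced powers (or squares) of the $z_j$, except for those that vanish by instability, and these vanish on $\varphi(z_j)$ as well. By the claim and the Cartan formula, $\Phi$ is an algebra map commuting with the Steenrod algebra. The same construction applied to $\varphi^{-1}$ gives an inverse, again by the claim. Now apply Theorem \ref{DW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose $D$ at least as large as all the numbers $D(n,\V)$, and form the flat tower for $(\G,n,D)$. Take $X=X_{2D+2}\times\T^j$ for any $j\ge0$, with $\G$ acting trivially on the torus. The group $\Gamma=\pi_1(X/\G)$ is torsion free and contains $\Gamma_{2D+2}$. With $k=\dim X$ we have
\[
M:=N\times_\G X=(N\times\R^k)/\Gamma ,
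\]
where $\Gamma$ acts on $N$ through $\G$.

Let $f:M\to M'$ be a homotopy equivalence, and use it to identify $\pi_1(M')$ with $\Gamma$. By Theorem \ref{CG}, $M'=(N'\times\R^l)/\Gamma$ for a diagonal isometric action. The action on $\R^l$ is proper since $N'$ is compact, and hence free since $\Gamma$ is torsion free. The map $f$ lifts to a $\Gamma$-equivariant map
\[
\tilde f:N\times\R^k\to N'\times\R^l ,
\]
which induces a homotopy equivalence between the quotients by any subgroup of $\Gamma$. In particular $N'\simeq N$, so $\dim N'=n$. By Proposition \ref{hidden}, $\Gamma_{2D}$ acts on $N'$ through an isometric action of $\G$.

It remains to compare the fixed point sets of a non-trivial $\V$. Form the spaces \eqref{Zi} for $(Z,E)=(N,\R^k)$ and for $(Z,E)=(N',\R^l)$. Forgetting the factor $E\V$ does not change their homotopy types. So $\tilde f\times\mathrm{id}$ induces homotopy equivalences $N_i\to N_i'$. These commute with the projections to $B\V$ and with the coverings from level $i$ to level $i+1$. They therefore identify the images of
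\[
H^*(N_{2D})\to H^*(N_D)\qquad\text{and}\qquad H^*(N'_{2D})\to H^*(N'_D)
\]
as $R$-algebras with Steenrod operations. By Lemma \ref{approx} this is a $D$-equivalence between $N$ and $N'$, and Lemma \ref{finite} completes the proof.
\end{proof}

\section{Open books and reflection groups}

We first provide the metrics in Theorem \ref{A}. Shrinking the fibers of a sphere bundle gives almost non-negative curvature by Fukaya and Yamaguchi \cite[Theorem 0.18]{FY}, and positive Ricci curvature by Nash \cite{Na}. We include the argument to show that one invariant family does both.

\begin{lem}[Small fibers]\label{metrics}
Let a finite group $\G$ act isometrically on a closed manifold $S$ with $\sec\ge0$ and $\Ric>0$. Let $\xi$ be a $\G$-vector bundle over $S$ of rank $r\ge3$ with an invariant orientation. Then $\Sph(\xi)$ has invariant metrics $g_t$, for small $t>0$, with $\Ric>0$, $\sec\ge-Ct$ and $\diam\le C$, where $C$ is independent of $t$.
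\end{lem}

\begin{proof}
Choose an invariant inner product and metric connection on $\xi$. Let $P$ be the bundle of oriented orthonormal frames, with connection form $\omega$ and curvature $\Omega$. Fix a biinvariant metric on $\SO(r)$, and give $P$ the metric $g_S+t^2|\omega|^2$.

Write an orthonormal pair as $x+t^{-1}u$, $y+t^{-1}v$, with $x,y$ horizontal and $u,v\in\mathfrak{so}(r)$ of norm at most one. By O'Neill's formulas \cite[9.28]{Be}, its sectional curvature is
\[
R_S(x,y,y,x)+\frac1{4t^2}\,|[u,v]|^2+c\,\langle\Omega(x,y),[u,v]\rangle+O(t),
\]
where $c$ is a universal constant and the error is uniform. Completing the square in $[u,v]$ gives $\sec\ge-Ct$.

Let $g_t$ be the quotient metric on $\Sph(\xi)=(P\times\Sph^{r-1}(t))/\SO(r)$. It has the same lower curvature bound, and bounded diameter. The projection to $S$ is a Riemannian submersion with totally geodesic round fibers of radius proportional to $t$. Its horizontal distribution is independent of $t$. By the formulas for the canonical variation \cite[9.70]{Be}, the Ricci tensor of $g_t$, as a bilinear form, converges for $t\to0$ to the direct sum of the Ricci tensors of base and fiber. This limit is positive definite.
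\end{proof}

\begin{lem}[Forbidden Betti numbers]\label{three}
A closed connected orientable $3$-manifold $F$ with $\sec\ge0$ has $b_1(F;\F_5)\neq2$.
\end{lem}

\begin{proof}
By Theorem \ref{CG}, the universal cover is compact, or is $\Sph^2\times\R$ or flat $\R^3$.

In the first case $\pi_1(F)$ acts freely on a homology sphere. So its Sylow $5$-subgroups are cyclic, and $b_1(F;\F_5)\le1$. In the second case $\pi_1(F)$ maps onto $\Z$ or the infinite dihedral group. The kernel acts freely on $\Sph^2$ and so has order at most two. Again $b_1(F;\F_5)\le1$.

In the third case $F=\T^3/\HH$, where the holonomy group $\HH\subset\mathsf{SL}(3,\Z)$ has order prime to $5$. Thus $H^1(F;\F_5)=H^1(\T^3;\F_5)^\HH$. A linear map of $\F_5^3$ with determinant one and order prime to $5$ is the identity if it fixes a plane pointwise. So the invariant subspace is not two dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
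Let $N=\Sph(\xi)$ be the Model Example. Let $X$ be given by Theorem \ref{B} for $\G=\Z_5$ and $n=13$, and put $M=N\times_\G X$.

The products of the metrics in Lemma \ref{metrics} with the flat metric on $X$ descend to $M$. After a fixed rescaling they give (1). The cover $N\times X$ is diffeomorphic to $\Sph^3\times\Sph^3\times\Sph^7\times X$, so (2) follows from Bieberbach's theorem.

On fixed point sets, $q$ restricts to a map $\T^2\to\Sph^2$ of degree $\pm1$. The vectors of $\xi$ fixed by $\G$ form the pull back of $T\Sph^2$ under this map. Hence $N^\G$ is a circle bundle over $\T^2$ with Euler number $\pm2$. By the Gysin sequence, its Betti numbers over $\F_5$ are $1,2,2,1$.

Suppose $M$ is homotopy equivalent to a complete manifold $M'$ with $\sec\ge0$. Passing to a soul, we may assume that $M'$ is closed. By Theorem \ref{B}, $\G$ acts isometrically on the compact factor $N'$, and $F=N'^{\,\G}$ has the same Betti numbers over $\F_5$ as $N^\G$. Now $F$ is a closed totally geodesic submanifold, so it has $\sec\ge0$. It is orientable, since $N'$ is simply connected and the $\Z_5$ action gives the normal bundle of $F$ a complex structure. So $F$ is a connected orientable $3$-manifold with $b_1(F;\F_5)=2$, contradicting Lemma \ref{three}.
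\end{proof}

\begin{rem}[Infinite families]
In each sufficiently large dimension, infinitely many homotopy types satisfy (1) and (3). To see this, suspend a map $\Sph^2\to\Sph^2$ of degree $d$ by $\C^2$, and compose with $q$ to get an equivariant map $q_d$. The $11$-manifold $N_d=\Sph(q_d^*T\Sph^6)$ has $H^6(N_d;\Z)=\Z_{2d}$. Its fixed point set is the circle bundle over $\T^2$ with Euler number $\pm2d$. For $d$ prime to $5$ the proof above applies to $N_d\times_\G X$, with the same $X$ for all $d$.
\end{rem}

For Corollary \ref{C} we use the compact simply connected case of \cite[Theorem C]{FG}.

\begin{thm}[Fang--Grove]\label{FG}
Let $\W$ be a finite group generated by reflections of a closed simply connected manifold $N'$ with $\sec\ge0$. Then $\W=\prod_i\W_i\times\W_\Theta$, acting factorwise on a metric splitting
\[
N'=\prod_i\Sph^{k_i}\times\Theta\times N''.
\]
Here $\Sph^{k_i}$ is a standard sphere with some metric and a linear $\W_i$ action, all mirrors of $\W_\Theta$ in $\Theta$ meet, and the action on $N''$ is trivial.
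\end{thm}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\W=\prod_j\Z_2^{a_j+1}$ act on $N=\prod_j\Sph^{a_j}$ by coordinate reflections. Put $n=\sum a_j$ and $M=N\times_\W X$, with $X$ from Theorem \ref{B}. Consider the resulting $\W$ action on a compact factor $N'$.

Mod $2$ cohomology detects whether a closed manifold is empty, and the largest dimension of its components. It follows that $\W$ acts effectively on $N'$, and that the same elements are reflections on $N$ and on $N'$. Moreover, a set of reflections has a common fixed point in $N'$ exactly when it has one in $N$.

In Theorem \ref{FG} the reflections of each $\W_i$ commute, so their mirrors are orthogonal in the linear model. A minimal set of reflections with no common fixed point therefore consists of all the reflections of some $\W_i$, and has $k_i+1$ elements. In $N$ there are $\ell$ disjoint such sets, with $a_j+1$ elements. So $N'$ has distinct sphere factors of dimensions $a_1,\dots,a_\ell$. These dimensions add up to $n$, so there are no other factors.
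\end{proof}

\section{Normal bundles of souls: Quotients}

Let $S$ be a soul of an open manifold $M$ with $\sec\ge0$, and let $r$ be the distance to $S$. We work in a tube $U=\{r<\tau\}$, with $\tau$ smaller than the normal injectivity radius.

By Perelman's theorem \cite{Pe}, the nearest point projection $U\to S$ is a Riemannian submersion. Its horizontal geodesics are the curves $\exp v(t)$, where $v$ is a parallel normal field along a geodesic of $S$. Moreover, the strips $(t,s)\mapsto\exp(sv(t))$ are flat and totally geodesic. In particular $\nabla r^2$ is parallel along horizontal geodesics. Along $S$ we have $\Hess r^2=2g$ on normal vectors. Hence, for $\tau$ small,
\begin{equation}\label{hess}
dr^2(x)=0,\qquad \Hess r^2(x,\cdot)=0,\qquad \Hess r^2(u,u)\ge|u|^2
\end{equation}
for all horizontal $x$ and vertical $u$. We also need \cite[Corollary 10]{Wi1}.

\begin{thm}[Wilking]\label{wilking}
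Let $\gamma:\R\to M$ be a geodesic in a manifold with $\sec\ge0$. Let $\mathcal J$ be a space of normal Jacobi fields along $\gamma$, of dimension $\dim M-1$, such that $\langle J_1',J_2\rangle=\langle J_1,J_2'\rangle$ for all $J_1,J_2\in\mathcal J$. Then $\mathcal J$ is the direct sum of its parallel fields and the span of its fields that vanish somewhere.
\end{thm}

Let $\mu$ be a parallel subbundle of the normal bundle of $S$, and let $Q\subset U$ be the image under $\exp$ of its vectors of length less than $\tau$. This submanifold contains every horizontal geodesic that meets it. The next lemma adapts the argument used in \cite{Wi1} for dual leaves.

\begin{lem}[Vertical bending]\label{bending}
The second fundamental form of $Q$ satisfies $\II(x,\cdot)=0$ for all horizontal $x$.
\end{lem}

\begin{proof}
Horizontal geodesics stay in $Q$, so by polarization $\II$ vanishes on pairs of horizontal vectors. Let $x$ be a horizontal unit vector, $u$ a vertical vector tangent to $Q$, and $w$ a vector normal to $Q$, all at the same point. We must show that $\langle\II(x,u),w\rangle=0$.

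Let $\gamma$ be the geodesic with $\gamma'(0)=x$. Let $\mathcal J$ consist of the variation fields of families of unit speed horizontal geodesics starting on the fiber through $\gamma(0)$. Theorem \ref{wilking} applies to $\mathcal J$. If $P\in\mathcal J$ is parallel, then
\begin{equation}\label{orth}
\langle J,P\rangle'=\langle J',P\rangle=\langle J,P'\rangle=0\qquad\text{for all }J\in\mathcal J .
\end{equation}
So parallel fields are everywhere orthogonal to the fields with a zero.

Suppose $J\in\mathcal J$ vanishes at $t_0$. Then $J'(t_0)$ is horizontal, being the derivative of a family of horizontal vectors whose foot point is stationary to first order. So $J$ also arises from a family of horizontal geodesics through $\gamma(t_0)$, and is everywhere tangent to $Q$.

The vector $w$ is vertical, so it is the initial value of a field in $\mathcal J$. Write $w=P(0)+J_0(0)$ according to Theorem \ref{wilking}. Since $J_0(0)$ is orthogonal to both $w$ and $P(0)$, we get $w=P(0)$. Finally, extend $x$ to a horizontal unit field along a vertical curve in $Q$ with velocity $u$. The resulting variation lies in $Q$, and gives $J\in\mathcal J$ with $J(0)=u$. By \eqref{orth},
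\[
\langle\II(x,u),w\rangle=\langle J'(0),P(0)\rangle=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
(1) We may assume $\mu\ne0$. Let $a,b$ be tangent to $Q$, with vertical parts $u,v$. By Lemma \ref{bending}, the second fundamental form contributes to the Gauss equation a quadratic form in $u\wedge v$. Hence
\[
R_Q(a,b,b,a)\ge-C\,|u\wedge v|^2 ,
\]
with $C$ independent of the small number $\tau$.

Put $h=-\log(\tau^2-r^2)$, and give $Q$ the metric $\hat g=g+dh^2$ of the graph of $h$. It is complete because $h$ is proper. Since $\nabla r^2$ is tangent to $Q$, the relations \eqref{hess} also hold intrinsically on $Q$. So $\Hess h$ has the horizontal space in its kernel, and is at least $g/(\tau^2-r^2)$ on vertical vectors. Also $|dh|=2r/(\tau^2-r^2)$. The Gauss equation for the graph gives
\begin{align*}
\hat R(a,b,b,a)&=R_Q(a,b,b,a)+\frac{\Hess h(u,u)\Hess h(v,v)-\Hess h(u,v)^2}{1+|dh|^2}\\
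&\ge\Big(\frac1{(\tau^2-r^2)^2+4r^2}-C\Big)\,|u\wedge v|^2 .
\end{align*}
This is non-negative for $\tau$ small. Clearly $Q$ is diffeomorphic to the total space of $\mu$, and $S\subset Q$ is totally geodesic with its original metric.

To see that $S$ is a soul of $\hat g$, fix $o\in S$. The radial geodesics of $\hat g$ are rays, and Perelman's strips in $Q$ remain intrinsically flat. Every point outside $S$ lies on such a strip bounded by a ray $c$ from $o$. So the Busemann function $\lim_{s\to\infty}(s-d(\cdot,c(s)))$ is positive at that point. On the other hand, the Busemann functions of all rays from $o$ are convex, and hence vanish on $S$. The soul construction at $o$ therefore yields $S$.

(2) With $\xi$ and $X$ as in the proof of Theorem \ref{A}, let $\nu=\xi\times_\G X$. It is a bundle over the locally symmetric space $(\Sph^3\times\Sph^3)\times_\G X$, and is trivial over the cover $\Sph^3\times\Sph^3\times X$. Equivariantly, $\xi\oplus\varepsilon$ is the product bundle with fiber $\R^3\oplus\C^3$. So the total space of $\nu\oplus\varepsilon$ is a free isometric quotient of $\Sph^3\times\Sph^3\times\R^9\times X$, and has $\sec\ge0$.

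Suppose the total space of $\nu$ had a complete metric with $\sec\ge0$, and let $\nu'$ be the normal bundle of a soul. By \eqref{hess}, small tubes around the soul are convex, so $\Sph(\nu')$ has $\sec\ge0$, as observed in \cite{GW}. Identify the total spaces of $\nu$ and $\nu'$ by the soul theorem. Choose complements of closed disc bundles $O_1\supset O_1'\supset O_2\supset O_2'$, alternately for $\nu$ and $\nu'$. The inclusions $O_2\subset O_1$ and $O_2'\subset O_1'$ are homotopy equivalences, hence so is $O_2\subset O_1'$. Thus $\Sph(\nu')\simeq\Sph(\nu)=N\times_\G X$, contradicting Theorem \ref{A}.
\end{proof}

We close with the question left open by Theorem \ref{A}.

\begin{problem}
Is there an almost non-negatively curved closed manifold with finite fundamental group that admits no metric with $\sec\ge0$?
\end{problem}

\end{document}
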